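\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainthm}{Theorem A}
\newtheorem*{mainthm2}{Theorem B}
\newcommand{\W}{\mathcal{W}}
\newcommand{\R}{\mathcal{R}_0}
\newcommand{\K}{\mathbb{K}}
\newcommand{\KK}{KK^{\Gamma}}
\newcommand{\Bc}{B_{\mathfrak{c}}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Emb}{\mathrm{Emb}}

\begin{document}
\title[Amenable group actions on the Razak-Jacelon algebra]{A dynamical Kirchberg-Phillips type theorem for the Razak-Jacelon algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a countable discrete amenable group. We show that strongly outer actions of $\Gamma$ on the Razak-Jacelon algebra $\W$ are classified up to cocycle conjugacy by equivariant $KK$-theory alone, and we determine the range of this invariant. Moreover, $\KK$ classifies the cocycle embeddings between such actions up to asymptotic unitary equivalence and computes the homotopy groups of their cocycle automorphism groups. In particular, tensoring with $\mathcal{O}_\infty$ is a bijection from the classes of strongly outer actions on $\W$ onto those of outer actions on $\mathcal{O}_2\otimes\K$, and $\Gamma$ has a unique strongly outer action on $\W$ if and only if it is torsion-free.
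\end{abstract}
\maketitle

\section{Introduction}

The Razak-Jacelon algebra $\W$ (\cite{J}, \cite{Raz}) is singled out among simple separable nuclear $\mathcal{Z}$-stable C$^*$-algebras by two properties (\cite{CE}, \cite{EGLN}). It is $KK$-equivalent to $\{0\}$, and it is monotracial, that is, it has a unique tracial state and no unbounded traces. Its place among stably finite C$^*$-algebras is therefore similar to that of $\mathcal{O}_2$ among Kirchberg algebras. In this paper, we show that this similarity becomes an exact correspondence for actions of amenable groups.

Following Szab\'o's work \cite{Sza1} on strongly self-absorbing C$^*$-algebras, Nawata \cite{Na2} proved that $\Gamma$ has only one strongly outer action on $\W$ up to cocycle conjugacy if $\Gamma$ is in the class $\mathfrak{C}$ generated from the trivial group by increasing unions and extensions by $\mathbb{Z}$. He also studied $\W$-absorbing actions in \cite{Na1} and \cite{Na3}, and classified aperiodic automorphisms of $\W$ in \cite{Na4}. For Kirchberg algebras, outer actions of all amenable groups are classified by $\KK$ (Gabe and Szab\'o \cite{GS2}). Recently, Gardella \cite{Ga} classified strongly outer actions on \emph{unital} stably finite classifiable C$^*$-algebras by $\KK$, traces and a compatibility condition between them. Our main theorem treats all amenable groups on $\W$, and it classifies morphisms as well as actions. It needs no compatibility condition and no UCT assumption on crossed products. See Section \ref{sec:pre} for the terminology.

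\begin{mainthm}(Theorem \ref{thm:main}.)\ \\
Let $\Gamma$ be a countable discrete amenable group, and let $\alpha$ and $\beta$ be strongly outer actions of $\Gamma$ on $\W$.\\
(1) Every invertible element of $\KK(\alpha,\beta)$ is the class of a cocycle conjugacy. Hence $\alpha$ and $\beta$ are cocycle conjugate if and only if they are $\KK$-equivalent.\\
(2) A separable nuclear $\Gamma$-algebra is $\KK$-equivalent to a strongly outer action on $\W$ if and only if its underlying C$^*$-algebra is $KK$-equivalent to $\{0\}$.\\
(3) Taking $\KK$-classes is a bijection from the cocycle embeddings $(\W,\alpha)\to(\W,\beta)$, modulo asymptotic unitary equivalence, onto $\KK(\alpha,\beta)$.\\
(4) The group $\Aut(\alpha)$ of cocycle conjugacies from $\alpha$ to itself satisfies
$\pi_0(\Aut(\alpha))\cong\KK(\alpha,\alpha)^{\times}$ and $\pi_n(\Aut(\alpha))\cong\KK_n(\alpha,\alpha)$ for $n\geq1$.
\end{mainthm}

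It follows that the theorem of \cite{Na2} holds for every torsion-free amenable group, and that the space of cocycle conjugacies is then weakly contractible. Every other amenable group has continuum many strongly outer actions on $\W$. In all cases, $\alpha\mapsto\alpha\otimes\id_{\mathcal{O}_\infty}$ identifies strongly outer actions on $\W$ with outer actions on $\mathcal{O}_2\otimes\K$ (Corollary \ref{cor:main}).

The classification rests on the following theorem, which splits a cocycle embedding into independent $KK$-theoretic and von Neumann algebraic parts. Here $\tilde\beta$ is the extension of $\beta$ to the injective II$_1$ factor $\R$, and $N(\beta)=\{g\in\Gamma\mid\tilde\beta_g\text{ is inner}\}$.

\begin{mainthm2}(Theorem \ref{thm:emb}.)\ \\
Let $\alpha$ and $\beta$ be actions of a countable discrete amenable group $\Gamma$ on $\W$. Assume that $\alpha$ is outer and $N(\beta)$ is torsion-free. Then the asymptotic unitary equivalence classes of cocycle embeddings $(\W,\alpha)\to(\W,\beta)$ correspond bijectively to the pairs consisting of\\
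(i) an element of $\KK(\alpha,\beta)$, and\\
(ii) an approximate unitary equivalence class of cocycle embeddings $(\R,\tilde\alpha)\to(\R,\tilde\beta)$.
\end{mainthm2}

This also classifies outer actions $\beta$ with $N(\beta)$ torsion-free (Corollary \ref{cor:outer}). We do not treat the case where $N(\beta)$ has torsion.

We lift maps through the trace-kernel extension, as in Schafhauser's work \cite{Sch} and in \cite{CGSTW}. The equivariant form of this strategy, in which a lift with a prescribed $\KK$-class is compared with its reindexings, is used in \cite{Ga}. We work with continuous paths instead of sequences, which gives exact control of $\KK$-classes. Our main tool is an embedding of equivariant Hilbert modules into the trace-kernel ideal of the path algebra (Lemma \ref{lem:realize}). It lets us remove the extra summand in the stable uniqueness theorem of \cite{GS1}, and its proof adapts the excision and averaging techniques for property (SI) in \cite{MS} and \cite{Sza2}. We also use Phillips' reparametrization argument \cite{Ph} and Murray-von Neumann equivalence of morphisms as in \cite{Gabe}. Part (4) of Theorem A is modelled on Dadarlat's theorem \cite{D2} for Kirchberg algebras.

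\section{Preliminaries}\label{sec:pre}

\subsection{Notation and basic definitions}

Throughout, $\Gamma$ is a countable discrete amenable group with identity $\iota$. We write $\lambda$ both for the left regular representation and for the canonical unitaries of a crossed product. Fix a continuous path $(\eta_s)_{s\ge0}$ of positive unit vectors in $\ell^2(\Gamma)$, with a common finite support on each bounded interval, such that $\|\lambda_g\eta_s-\eta_s\|\to0$ for any $g$. A $\Gamma$-algebra is a C$^*$-algebra with an action of $\Gamma$. We denote by $B^\sim$ the algebra $B$ with a new unit adjoined.

As in \cite{Sza3}, a \textit{cocycle morphism} $(\varphi,u):(A,\alpha)\to(B,\beta)$ consists of a $*$-homomorphism $\varphi$ and unitaries $u_g\in M(B)$ with $u_{gh}=u_g\beta_g(u_h)$ and $\varphi\circ\alpha_g=\Ad(u_g)\circ\beta_g\circ\varphi$. It is \textit{proper} if $u_g\in1+B$, a \textit{cocycle embedding} if $\varphi$ is injective and nondegenerate, and a \textit{cocycle conjugacy} if $\varphi$ is bijective. Put
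$$
\varphi_g(a):=\varphi(a)u_g,\qquad \Ad(w)\circ(\varphi,u):=(\Ad(w)\circ\varphi,\ wu_g\beta_g(w)^*).
$$
Then $a\lambda_g\mapsto\varphi_g(a)\lambda_g$ is a $*$-homomorphism of crossed products. Cocycle embeddings $(\varphi,u)$ and $(\psi,v)$ are \textit{asymptotically unitarily equivalent} if there is a norm continuous path of unitaries $w_t\in B^\sim$ such that
$$
\lim_{t\to\infty}\|w_t\varphi_g(a)\beta_g(w_t)^*-\psi_g(a)\|=0\qquad(a\in A,\ g\in\Gamma).
$$
Equivalently, $\Ad(w_t)\circ\varphi\to\psi$ pointwise and $w_tu_g\beta_g(w_t)^*\to v_g$ strictly.

For actions $\alpha$ and $\beta$ on $\W$, let $\Emb(\alpha,\beta)$ be the space of cocycle embeddings, with the topology of pointwise norm convergence of all the maps $\varphi_g$. The cocycle conjugacies in $\Emb(\alpha,\alpha)$ form a topological group $\Aut(\alpha)\subset\Aut(\W\rtimes_\alpha\Gamma)$. The letter $X$ always denotes a non-empty finite CW complex. Only part (4) of Theorem A needs $X$ to be more than a point. Put $\W_X:=C(X,\W)$, with the pointwise action $\beta_X$. A cocycle embedding $(\W,\alpha)\to(\W_X,\beta_X)$ is the same as a continuous map $X\to\Emb(\alpha,\beta)$, and we call its values its \textit{fibres}.

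Let $\tau$ be the tracial state of $\W$, and identify $\pi_\tau(\W)''$ with $\R$. An action $\beta$ on $\W$ is \textit{strongly outer} if $N(\beta)=\{\iota\}$. Each element of $\Emb(\alpha,\beta)$ preserves $\tau$, so it extends to a cocycle embedding $(\R,\tilde\alpha)\to(\R,\tilde\beta)$. \textit{Approximate unitary equivalence} of cocycle embeddings of $\R$ is defined by the formula above, with a sequence of unitaries in $\R$ and the norm $\|\cdot\|_2$. By Ocneanu's theorem \cite[Chapters 1 and 2]{Oc}, an action of $\Gamma$ on $\R$ is determined up to cocycle conjugacy by the subgroup acting by inner automorphisms and the characteristic invariant.

We also write $\tau$ for $\tau\otimes\mathrm{Tr}$, and $d_\tau(a)$ for the trace of the support projection of $a\geq 0$.

\begin{pro}\label{pro:reg}
Let $Y$ be a compact metrizable space, $H$ a separable Hilbert space and $D=C(Y,\W\otimes\K(H))$.\\
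(1) If $c,k\in D_+$ satisfy $k(y)\neq0$ and $2d_\tau(c(y))\le d_\tau(k(y))$ for all $y$, then for any $\varepsilon>0$ there is $r\in\overline{kD}$ with $r^*r=(c-\varepsilon)_+$.\\
(2) We have $D\subset\overline{\mathrm{GL}(D^\sim)}$. A countably generated Hilbert $C(Y,\W)$-module all of whose fibres have $\tau$-dimension one is isomorphic to $C(Y,\W)$.\\
(3) For any hereditary subalgebra $D_0\subset D$, the group of unitaries in $1+D_0$ is connected.
\end{pro}
\begin{proof}
The algebra $D$ is nuclear and $\mathcal{Z}$-stable, its quotients are stably projectionless, and its ideals have trivial $K$-theory. A lower semicontinuous trace which is finite on a full positive element is densely finite, so it is $\mu\otimes\tau$ for a finite measure $\mu$ on $Y$. Hence (1) is strict comparison (\cite{Ror2}, \cite[Proposition 6.2]{ERS}). Part (2) follows from \cite{Rob2}: $\mathcal{Z}$-stable algebras with projectionless quotients lie in the closure of the invertibles, and their modules $\overline{aD}$ are classified by dimension functions. Part (3) follows from $K_1$-injectivity of $\mathcal{Z}$-stable algebras \cite{Ji}.
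\end{proof}

\subsection{Equivariant $KK$-theory}

If $D$ is not separable, then $\KK(A,D)$ means the inductive limit over the separable invariant subalgebras of $D$. We use the following consequences of the Higson-Kasparov theorem \cite{HK}.

\begin{thm}\label{thm:HK}
(1) An element of $\KK(A,B)$ is invertible if its restriction to every finite subgroup is invertible. The algebras induced from finite subgroups generate $\KK$ as a localizing subcategory.\\
(2) If $A$ is separable and nuclear, then $\KK(A,\,\cdot\,)$ has a natural six-term exact sequence for every extension of $\Gamma$-algebras.
\end{thm}

Part (1) is \cite[Theorem 8.5]{MN}. Together with \cite[Theorem 7.1]{MN}, it gives $\KK\cong RKK^\Gamma(\underline{E}\Gamma)$. Hence (2) is \cite[Proposition 5.7]{KS} for separable extensions, and the general case follows by taking inductive limits.

Let $A$ and $I$ be separable $\Gamma$-algebras. An \textit{$(A,I)$-module} $(E,\rho,U)$ is a countably generated Hilbert $I$-module $E$ with a compatible action $U$ of $\Gamma$ and an equivariant, possibly degenerate, representation $\rho:A\to\mathbb{L}(E)$. A \textit{Cuntz pair} consists of two such structures $(\rho^\pm,U^\pm)$ on the same $E$ for which $\rho^+(a)-\rho^-(a)$ and $U^+_g(U_g^-)^{-1}-1$ are compact. By Kasparov's stabilization theorem, this agrees with the definition in \cite{Th} and \cite{GS1} up to a trivial summand. Homotopy classes of Cuntz pairs form a group, in which the inverse interchanges the two structures. Its quotient by the pairs with $\rho^\pm=0$ is $\KK(A,I)$. A pair is \textit{anchored} if $((0,U^+),(0,U^-))$ is null-homotopic. Adding $((0,U^-),(0,U^+))$ shows that every class has an anchored representative.

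\begin{thm}(Gabe-Szab\'o \cite{GS1}.)\label{thm:GS}
Let $(\rho^\pm,U^\pm)$ be an anchored Cuntz pair on $E$ whose class in $\KK(A,I)$ is zero. Then there exist an $(A,I)$-module $(F,\rho,U)$ and a norm continuous path of unitaries $w_s\in1+\K(E\oplus F)$ with $w_0=1$ such that, in norm as $s\to\infty$,
$$
w_s(\rho^+\oplus\rho)(a)w_s^*\to(\rho^-\oplus\rho)(a),\qquad
w_s(U_g^+\oplus U_g)w_s^*\to U^-_g\oplus U_g .
$$
\end{thm}

The class $[\varphi,u]$ of a cocycle morphism is that of the correspondence $\overline{\varphi(A)B}$ with the action $u_g\beta_g$. It is invariant under homotopy and unitary conjugation. If two proper cocycle morphisms agree modulo an invariant ideal $I\subset B$, then they define a Cuntz pair on the module $I$. The image of its class in $\KK(A,B)$ is the difference of their classes.

\subsection{Path algebras}

For a $\Gamma$-algebra $(B,\beta)$, put
$$
\Bc:=C_b([0,\infty),B)/C_0([0,\infty),B).
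$$
It contains $B$ as the constant paths, and we denote the induced action by $\beta$ again. Unitaries in $1+\Bc$ are represented by paths of unitaries in $1+B$.

\begin{lem}\label{lem:inj}
If $A$ is separable and nuclear, then $\KK(A,B)\to\KK(A,\Bc)$ is injective.
\end{lem}
\begin{proof}
Since $C_0([0,\infty),B)$ is equivariantly contractible, Theorem \ref{thm:HK} identifies $\KK(A,\Bc)$ with $\KK(A,C_b([0,\infty),B))$. Evaluation at $0$ gives a left inverse.
\end{proof}

We shall use the following \textit{diagonal argument}. Consider countably many conditions $\|F_j(z)\|_{(j)}\le c_j$ on countably many unknowns $z_k\in\Bc$. Here $F_j$ is a $*$-polynomial in the unknowns, their translates and fixed elements of $\Bc$, and $\|\cdot\|_{(j)}$ is a continuous seminorm on $B$, extended to $\Bc$ by $\limsup$. Suppose that there are bounded \emph{norm continuous} paths $s\mapsto z_k(s)\in\Bc$ with $\limsup_s\|F_j(z(s))\|_{(j)}\le c_j$ for all $j$. Then the conditions have an exact solution.

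Indeed, lift these paths to bounded continuous paths $s\mapsto z_k(s,\cdot)$ in $C_b([0,\infty),B)$. By compactness of $[0,m]$, there is $t_m$ such that
$$
\|F_j(z(s,t))\|_{(j)}\le\|F_j(z(s))\|_{(j)}+1/m\qquad(j,s\le m,\ t\ge t_m).
$$
Hence $t\mapsto z_k(s(t),t)$ is a solution if $s(t)\to\infty$ continuously and slowly enough.

A continuous function $r:[0,\infty)\to[0,\infty)$ with $r(t)\to\infty$ induces an endomorphism $r^*$ of $\Bc$. The next lemma is an equivariant form of an argument in \cite[Section 1.3]{Ph}. See \cite[Theorem 4.10]{Sza3} for sequences.

\begin{lem}\label{lem:repar}
Let $A$ be separable, and let $\Phi:A\to\Bc$ be an equivariant $*$-homomorphism. Assume that every $r^*\circ\Phi$ is conjugate to $\Phi$ by an invariant unitary in $1+\Bc$. Then there is a unitary $w\in1+\Bc$ such that $\Ad(w)\circ(\Phi,1)$ is a proper cocycle morphism into $B$.
\end{lem}
\begin{proof}
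Let $z_1,z_2,\dots$ be a list of paths in $B^\sim\rtimes\Gamma$, consisting of the constant paths $\lambda_g$ and of representatives of $\Phi(a)$ for $a$ in a countable dense set. We claim that for each $m$ there is $t_m$ with the following property. Whenever $t_m\le s<s'$, there is a continuous path $v$ of unitaries in $1+B$ on $[s,s']$ such that
$$
v(s)=1,\qquad\|v(t)z_k(t)v(t)^*-z_k(s)\|<2^{-m}\quad(k\le m,\ s\le t\le s').
$$
Otherwise this fails on intervals $[s_n,s'_n]$ with $s_n\to\infty$. Choose $r_1$ and $r_2$ so that, on $[2n,2n+1]$, $r_1$ runs linearly through $[s_n,s_n']$ and $r_2=s_n$. An invariant unitary conjugating $r_1^*\circ\Phi$ to $r_2^*\circ\Phi$ gives paths $v_n$ on $[s_n,s_n']$ whose errors tend to $0$. For large $n$, the path $v_n(s_n)^*v_n(t)$ gives a contradiction.

We may assume that $t_m$ increases to $\infty$. Take such a path $v_m$ on $[t_m,t_{m+1}]$. Put $w=1$ on $[0,t_1]$ and $w(t)=w(t_m)v_m(t)$ on $[t_m,t_{m+1}]$. Then each $w(t)z_k(t)w(t)^*$ converges in norm, as required.
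\end{proof}

\section{Lifting type theorem}\label{sec:lift}

In this section we classify equivariant lifts through the trace-kernel extension of a path algebra (Theorem \ref{thm:lift}).

Fix an action $\beta$ on $\W$ and a unitary representation of $\Gamma$ on a separable Hilbert space $H$. Put
$$
B:=\W_X\otimes\K(H),\qquad M:=\R\otimes\K(H)\subset\R\bar\otimes\mathbb{B}(H),
$$
and denote the diagonal actions by $\beta$. On $\R\bar\otimes\mathbb{B}(H)$, define an invariant norm by
$$
\|b\|_\tau:=\inf\{\|b_1\|_2+\|b_2\|\mid b=b_1+b_2\}.
$$
It satisfies $\|b^*\|_\tau=\|b\|_\tau$ and $\|abc\|_\tau\le\|a\|\|b\|_\tau\|c\|$, and it equals $\|\cdot\|_2$ if $H=\mathbb{C}$. On bounded sets it describes convergence in measure: $\|b_n\|_\tau\to0$ if and only if $d_\tau((|b_n|-\varepsilon)_+)\to0$ for all $\varepsilon>0$. For $b\in B$, put $\|b\|_\tau:=\max_x\|b(x)\|_\tau$. Set
$$
J:=\{b\in\Bc\mid\lim_{t\to\infty}\|b(t)\|_\tau=0\},\qquad Q:=\Bc/J,
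$$
and let $q$ be the quotient map. By Kaplansky's density theorem and partitions of unity, $Q$ is the algebra of bounded $\|\cdot\|_\tau$-continuous maps $[0,\infty)\times X\to M$, modulo those vanishing at infinity in $\|\cdot\|_\tau$.

Let $A$ be a simple separable nuclear C$^*$-algebra without non-zero projections, and let $\alpha$ be an outer action on $A$. Let $\theta_x:A\to M$ $(x\in X)$ be injective equivariant $*$-homomorphisms such that $x\mapsto\theta_x(a)$ is $\|\cdot\|_\tau$-continuous for any $a$. They define $\theta:A\to Q$. Put
$$
\mathcal{P}:=q^{-1}(\theta(A)),\qquad p:=\theta^{-1}\circ q:\mathcal{P}\to A .
$$
We call a separable invariant subalgebra $P\subset\mathcal{P}$ \textit{admissible} if $p(P)=A$. A \textit{cocycle lift} is a cocycle morphism $(\varphi,u):A\to\mathcal{P}$ with $p\circ\varphi=\id_A$ and $u_g\in1+J$.

\begin{lem}\label{lem:realize}
Let $P$ be admissible, $I=P\cap J$, and let $(E,\rho,U)$ be an $(A,I)$-module. Then there exists an injective equivariant $*$-homomorphism $\kappa:\K(I\oplus E)\to J$ such that
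$$
\kappa(b\oplus0)=b,\qquad y\kappa(k)=\kappa\big((y\oplus\rho(p(y)))k\big)
$$
for any $b\in I$, $y\in P$ and $k\in\K(I\oplus E)$.
\end{lem}
\begin{proof}
We extend $p$, $\rho$ and states unitally to the unitizations.

\textit{Step 1.} There is a pure state $f$ on $A$ which is inequivalent to $f\circ\alpha_g$ for all $g\ne\iota$. Indeed, repeated use of \cite[Lemma 1.1]{Kis} gives positive elements $e_n$ of norm one with $e_ne_{n+1}=e_{n+1}$ and $\|e_na\alpha_g(e_n)\|\to0$ for $a\in A$ and $g\neq\iota$, and any pure state with $f(e_n)=1$ for all $n$ will do.

Put $\sigma:=f\circ p$. As in \cite{AAP}, let $h:=e(1-k)e$, where $e\in P$ is a positive contraction with $\sigma(e)=1$, and $k$ is a strictly positive contraction in $\{y\in P\mid\sigma(y^*y+yy^*)=0\}$. Then $\sigma$ is the only state of $P$ taking the value $1$ at $h$. For $y\in P^\sim$ and $g\ne\iota$, we have
\begin{equation}\label{eq:exc}
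\|h^n(y-\sigma(y))h^n\|\to0,\qquad\|h^ny\beta_g(h)^n\|\to0 .
\end{equation}
The first limit holds because, for any states $\sigma_n$, a weak$^*$ cluster point of $\sigma_n(h^n\,\cdot\,h^n)$ vanishes on $1-h$ and hence is a multiple of $\sigma$. It implies
$$
\limsup_n\|h^ny\beta_g(h)^n\|^2\le\sigma(y\beta_g(h)^my^*)
$$
for each $m$. The right-hand side tends to $0$ because, by the choice of $f$, the element $\beta_g(h)$ fixes no unit vector in the GNS representation of $\sigma$.

\textit{Step 2.} Let $c$ be a strictly positive contraction in $I$. We construct $r\in\Bc$ with $r^*r=c$ and $hr=r$. Represent $h$ and $c$ by paths of positive contractions. Replacing $c(t)$ by $(c(t)-\varepsilon(t))_+$, where $\varepsilon(t)\to0$ slowly, we may assume that $\sup_xd_\tau(c(t,x))\to0$.

Since $A$ is projectionless, $1$ is not isolated in the spectrum of $p(h)$. Hence there are $f_j\in C_0((0,1])_+$ with disjoint supports such that $\mathrm{supp}\,f_j\subset[1-1/j,1]$ and $f_j(p(h))\ne0$. As $t\to\infty$, $f_j(h(t,x))$ converges to $\theta_x(f_j(p(h)))\neq0$ in $\|\cdot\|_\tau$, uniformly in $x$. Therefore
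$$
\liminf_{t\to\infty}\inf_{x\in X}d_\tau(f_j(h(t,x)))>0\qquad\text{for each }j.
$$
Choose $j(n)\to\infty$ with $j(n)\ne j(n+1)$, so slowly that Proposition \ref{pro:reg}(1) applies to $c$ and $f_{j(n)}(h)$ on $[n-1,n+1]\times X$ for all large $n$. We obtain $r_n$ in the closed right ideal generated by $f_{j(n)}(h)$ there, with $r_n^*r_n=(c-1/n)_+$. Then $r_n^*r_{n+1}=0$ on $[n,n+1]$ and $\|(1-h)r_n\|\le1/j(n)$. If $(\chi_n)$ is a partition of unity subordinate to these intervals, then $r:=\sum_n\chi_n^{1/2}r_n$ has the desired properties.

By \eqref{eq:exc}, $r^*yr=\sigma(y)c$ and $r^*y\beta_g(r)=0$ for $y\in P^\sim$ and $g\ne\iota$. Let $(\pi,H_f,\Omega)$ be the GNS representation of $f$. Then $\pi(p(y))\Omega\otimes c^{1/2}b\mapsto yrb$ extends to a linear map $T:H_f\otimes I\to J$ satisfying
\begin{equation}\label{eq:T}
(T\zeta)^*yT\zeta'=\langle\zeta,(\pi(p(y))\otimes1)\zeta'\rangle,\qquad(T\zeta)^*y\beta_g(T\zeta')=0\quad(g\ne\iota).
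\end{equation}

\textit{Step 3.} The representation $\pi$ of the nuclear algebra $A^\sim$ is faithful, and its image contains no non-zero compact operator. Kasparov's absorption theorem \cite[Theorem 6]{Kas} gives an adjointable isometry $W:\ell^2\otimes E\to H_f\otimes I$ intertwining $1\otimes\rho$ and $\pi\otimes1$ modulo compact operators. Put $W_s\xi:=W(\delta_s\otimes\xi)$, where $\delta_s$ is a continuous path of unit vectors tending weakly to $0$. Then $W_s^*(\pi(a)\otimes1)W_s\to\rho(a)$ in norm for $a\in A^\sim$. Define
$$
V_s\xi:=\sum_{g\in\Gamma}\eta_s(g)\,\beta_g(TW_{s'}U_g^{-1}\xi),
$$
where $s'$ is a continuous function of $s$. By \eqref{eq:T},
$$
\|\beta_g(V_s\xi)-V_sU_g\xi\|\le\|\lambda_g\eta_s-\eta_s\|\,\|\xi\|.
$$
If $s'$ grows fast enough, \eqref{eq:T} also gives $(V_s\xi)^*yV_s\xi'\to\langle\xi,\rho(p(y))\xi'\rangle$. The diagonal argument, applied to countable dense sets, yields $V:E\to\Bc$ with
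$$
\beta_g(V\xi)=VU_g\xi,\qquad(V\xi)^*yV\xi'=\langle\xi,\rho(p(y))\xi'\rangle\quad(y\in P^\sim).
$$
The second identity implies that $V$ is linear, that $V(E)\subset J$ and that $yV\xi=V\rho(p(y))\xi$. In particular $IV(E)=0$, so $\bar V(b,\xi):=b+V\xi$ preserves inner products on $I\oplus E$. Define $\kappa$ by sending the rank one operator $\zeta\langle\zeta',\cdot\,\rangle$ to $\bar V\zeta(\bar V\zeta')^*$.
\end{proof}

We extend $\kappa$ unitally in what follows.

\begin{lem}\label{lem:unique}
Let $P$ be admissible and $I=P\cap J$. Let $(\varphi,u),(\psi,v):A\to P$ be cocycle morphisms with $u_g,v_g\in1+I$, such that either both are cocycle lifts or $\varphi=\psi=0$. If they form an anchored Cuntz pair with class zero in $\KK(A,I)$, then they are conjugate by a unitary in $1+J$.
\end{lem}
\begin{proof}
Take $(F,\rho,U)$ and $w_s$ from Theorem \ref{thm:GS}, and take $\kappa$ for $F$ from Lemma \ref{lem:realize}. Equivariance of $\kappa$ gives $\kappa(w_s)u_g\beta_g(\kappa(w_s))^*\to v_g$. For cocycle lifts we also have
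$$
\kappa(w_s)\varphi(a)\kappa(w_s)^*-\psi(a)=\kappa\big(w_s(\varphi\oplus\rho)(a)w_s^*-(\psi\oplus\rho)(a)\big)\to0 .
$$
Now apply the diagonal argument, including the condition $\|w-1\|_\tau=0$.
\end{proof}

\begin{lem}\label{lem:exist}
If $[\id_A]\in p_*\KK(A,\mathcal{P})$, then there exists a cocycle lift.
\end{lem}
\begin{proof}
Choose an admissible $P$ and an anchored Cuntz pair $(\rho^\pm,U^\pm)$ on a Hilbert $P$-module $Y$ whose class is mapped to $[\id_A]$. Put $I:=P\cap J$ and $p_*Y:=Y\otimes_pA$. On $A\oplus p_*Y$, the structures
$$
(0\oplus\rho^+,\alpha\oplus U^+)\quad\text{and}\quad(\id_A\oplus\rho^-,\alpha\oplus U^-)
$$
form an anchored pair with class zero. Theorem \ref{thm:GS} gives an $(A,A)$-module $F$ and a path $w_s$.

We first reduce to $F=0$. Let $S_s$ be the isometry from $A\oplus p_*Y\oplus F$ to $A\oplus p_*Y\oplus(F\otimes\ell^2(\Gamma))$ which tensors the last coordinate with $\eta_s$. For both structures, it intertwines the representations exactly and the group actions asymptotically. Replacing $w_s$ by $1+S_s(w_s-1)S_s^*$, we may thus replace $F$ by $F\otimes\ell^2(\Gamma)$.

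The latter module lifts to $P$. Let $\chi:A\to P$ be a completely positive contractive section of $p$. Let $Y_g$ be the Hausdorff completion of $A\odot P$ for
$$
\langle a\otimes y,a'\otimes y'\rangle=y^*\,(\beta_g\circ\chi\circ\alpha_g^{-1})(a^*a')\,y'.
$$
The maps $\alpha_h\otimes\beta_h:Y_g\to Y_{hg}$ make $Y':=\bigoplus_gY_g$ an $(A,P)$-module, and $a\otimes y\mapsto ap(y)$ identifies $p_*Y'$ with $A\otimes\ell^2(\Gamma)$. Hence $p_*(F\otimes_AY')\cong F\otimes\ell^2(\Gamma)$. Adding $F\otimes_AY'$ to both structures on $Y$, we may assume that $F=0$.

Put $E:=YI$. The map $\K(P\oplus Y)\to\K(A\oplus p_*Y)$ is onto, with kernel $\K(I\oplus E)$. Since $w_0=1$, the path $w_s$ lifts to a path of unitaries $\tilde w_s\in1+\K(P\oplus Y)$. Put
$$
\varphi_s(a):=\tilde w_s(0\oplus\rho^+(a))\tilde w_s^*,\qquad
u_{s,g}:=\tilde w_s(\beta_g\oplus U_g^+)\tilde w_s^*(\beta_g\oplus U_g^-)^{-1}.
$$
These are cocycle morphisms into $\mathbb{L}(P\oplus Y)$ with the action $\Ad(\beta\oplus U^-)$. For $y\in P$, the operators $\varphi_s(p(y))-(y\oplus\rho^-(p(y)))$ and $u_{s,g}-1$ are compact, and their images in $\K(A\oplus p_*Y)$ tend to $0$. By the Bartle-Graves theorem, we can move them into $\K(I\oplus E)$ by perturbations which are continuous in $s$ and tend to $0$.

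Take $\kappa$ for $(E,\rho^-,U^-)$ from Lemma \ref{lem:realize}. Then
$$
(y\oplus\rho^-(p(y)))+k\longmapsto y+\kappa(k)\qquad(y\in P,\ k\in\K(I\oplus E))
$$
is a well-defined equivariant $*$-homomorphism from a C$^*$-subalgebra of $\mathbb{L}(P\oplus Y)$ to $\mathcal{P}$. It sends the perturbed paths to continuous paths which asymptotically satisfy all the relations of a cocycle lift, including contractivity. The diagonal argument completes the proof.
\end{proof}

\begin{thm}\label{thm:lift}
Assume that $\KK_*(A,Q)=0$. Then every element of $\KK(A,\Bc)$ is the class of an equivariant $*$-homomorphism $\Phi:A\to\Bc$ with $q\circ\Phi=\theta$. Two such lifts with the same class are conjugate by an invariant unitary in $1+J$.
\end{thm}
\begin{proof}
By Theorem \ref{thm:HK}, $\KK(A,J)\to\KK(A,\Bc)$ is bijective. Hence two equivariant lifts with the same class form a Cuntz pair with class zero over $P\cap J$, for a sufficiently large admissible $P$. The pair is anchored because both cocycles are trivial. Lemma \ref{lem:unique} gives the uniqueness.

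Let $\mathsf{y}\in\KK(A,\Bc)$. By naturality, the boundary map of $0\to J\to\mathcal{P}\to A\to0$ sends $[\id_A]$ to the boundary of $[\theta]=0$. So Lemma \ref{lem:exist} gives a cocycle lift $(\varphi,u)$. Choose an admissible $P$ containing $\varphi(A)$ and all $u_g-1$, so large that $\mathsf{y}-[\varphi,u]$ comes from some $\mathsf{z}\in\KK(A,I)$, where $I=P\cap J$. Represent $\mathsf{z}$ by a pair $(\rho^\pm,U^\pm)$ on $E$ which is the sum of an anchored pair and the pair $((0,\beta),(0,u\beta))$ on $I$. Take $\kappa$ for $(E,\rho^-,U^-)$, let $I'$ be its image, and put
$$
\varphi'(a):=\varphi(a)+\kappa\big(0\oplus(\rho^+(a)-\rho^-(a))\big),\qquad u'_g:=\kappa\big(u_g\oplus U_g^+(U_g^-)^{-1}\big).
$$
On the $I'$-$I$ imprimitivity bimodule $I\oplus E$, the pairs $(\varphi',u')$ and $(\varphi,u)$ act as $(\varphi\oplus\rho^+,u\beta\oplus U^+)$ and $(\varphi\oplus\rho^-,u\beta\oplus U^-)$, respectively. They agree modulo $I'$, so $(\varphi',u')$ is a cocycle lift. This bimodule is $\KK$-inverse to the inclusion $I\subset I'$, so $[\varphi',u']=\mathsf{y}$.

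Under the same Morita equivalence, $((0,u'),(0,1))$ becomes
$$
((0,u\beta),(0,\beta))\oplus((0,U^+),(0,U^-)),
$$
which is null-homotopic by our choice of the pair. Lemma \ref{lem:unique}, applied to $P+I'$, gives a unitary $w\in1+J$ with $wu'_g\beta_g(w)^*=1$. Then $\Phi:=\Ad(w)\circ\varphi'$ is the desired lift.
\end{proof}

\section{Existence and uniqueness type theorem}

In this section we prove Theorem B. We keep the notation $B$, $M$ and $Q$ of Section \ref{sec:lift}, and begin by verifying the assumption of Theorem \ref{thm:lift}.

Let $L:=L^\infty([0,1]^{\Gamma/N(\beta)}\times[0,1])$. The group $\Gamma$ acts on $L$ by the Bernoulli shift on the first factor and trivially on the last coordinate.

\begin{lem}\label{lem:central}
There are trace-preserving unital $*$-homomorphisms $\nu_s:L\to\R$ $(s\ge0)$, pointwise $\|\cdot\|_2$-continuous in $s$, such that
$$
\|[\nu_s(f),a]\|_2\to0,\qquad\|\tilde\beta_g(\nu_s(f))-\nu_s(g\cdot f)\|_2\to0\qquad(f\in L,\ a\in\R,\ g\in\Gamma).
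$$
\end{lem}
\begin{proof}
Embed $L$ equivariantly in $(\bigotimes_{\Gamma/N(\beta)}\R)\bar\otimes\R$, and let $\gamma$ be the action on this factor. Since $\gamma$ is trivial on $N(\beta)$, Ocneanu's theorem shows that $\tilde\beta$ is cocycle conjugate to $\tilde\beta\otimes\bigotimes_{n\ge0}\gamma$. The assertion is invariant under cocycle conjugacy, so we may work with the latter action. Let $\nu_n$ be the embedding into the $n$-th copy. For $0\le s\le1$, put $\nu_{n+s}:=(1-e)\nu_n+e\nu_{n+1}$, where $e:=\nu_{n+2}(1\otimes1_{[0,s]})$.
\end{proof}

\begin{pro}\label{pro:vanish}
Assume that $N(\beta)$ is torsion-free. If $A$ is a separable $\Gamma$-algebra whose underlying C$^*$-algebra is $KK$-equivalent to $\{0\}$, then $\KK_*(A,Q)=0$.
\end{pro}
\begin{proof}
Each finite subgroup $F\subset\Gamma$ injects into $\Gamma/N(\beta)$, so it acts essentially freely on the space underlying $L$. Choose a projection $e_F\in L$ whose $F$-translates form a partition of unity. Let $C\subset L$ be the separable unital invariant C$^*$-algebra generated by these projections.

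Let $S\subset Q$ be a separable invariant subalgebra. A representative $b$ of an element of $S$ maps $[0,n]\times X$ onto a $\|\cdot\|_\tau$-compact subset of $M$. Hence, if $s(t)\to\infty$ fast enough,
$$
f\otimes b\longmapsto\big((t,x)\mapsto(\nu_{s(t)}(f)\otimes1)b(t,x)\big)
$$
defines an equivariant $*$-homomorphism $C\otimes S\to Q$ extending the inclusion of $S$. It therefore suffices to show that $\KK_*(A,C\otimes S)=0$.

As an $F$-algebra, $C\otimes S$ is induced from the trivial group. For a separable $F$-algebra $D$, the adjunctions between induction and restriction \cite[Section 3.2]{MN} give
$$
\KK_*((\mathrm{Ind}_F^\Gamma D)\otimes A,C\otimes S)\cong KK^F_*(D\otimes A,C\otimes S)\cong KK_*(D\otimes A,e_FC\otimes S)=0 .
$$
The $\Gamma$-algebras $D'$ with $\KK_*(D'\otimes A,C\otimes S)=0$ form a localizing subcategory. By Theorem \ref{thm:HK}(1), it contains $\mathbb{C}$.
\end{proof}

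Let $D$ be $\Bc$ or $Q$. Consider cocycle morphisms from a separable $\Gamma$-algebra $A$ into $B$, and, if $D=Q$, also into $M\subset Q$. We say that $(\varphi,u)$ and $(\psi,v)$ are \textit{equivalent in} $D$ if there is a contraction $c\in D$ such that
$$
c\,\varphi_g(a)\beta_g(c)^*=\psi_g(a),\qquad c^*\psi_g(a)\beta_g(c)=\varphi_g(a)\qquad(a\in A,\ g\in\Gamma).
$$
Then $\varphi(a)=(c^*c)^n\varphi(a)(c^*c)^n$ for all $n$, and similarly for $\psi$. It follows that
\begin{equation}\label{eq:mvn}
c^*c\,\varphi(a)=\varphi(a),\qquad cc^*\psi(a)=\psi(a),\qquad c\,\varphi_g(a)=\psi_g(a)\beta_g(c).
\end{equation}
Let $(e_t)$ be a continuous approximate unit of $A$. Morphisms which are conjugate by a unitary multiplier $w$ of $D$ are equivalent, by $c=w\cdot(\varphi(e_t))_t$. Morphisms into $B$ whose equivariant correspondences are isomorphic via $T$ are equivalent in $\Bc$, by $c(t)=T(\varphi(e_t))$. Equivalence is clearly symmetric and transitive.

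For a cocycle embedding $(\varphi,u)$ of $(\W,\alpha)$ into $(\W_X,\beta_X)$, or a cocycle morphism into $(\R,\tilde\beta)$, put
$$
\hat u:=\sum_{h\in\Gamma}u_h\otimes e_{h,h},\qquad\hat\varphi:=\Ad(\hat u^*)\circ(\varphi\otimes\id_{\K(\ell^2(\Gamma))}).
$$
Since $u_g\otimes1=\hat u\,(\beta_g\otimes\Ad\lambda_g)(\hat u)^*$, the map $\hat\varphi$ is equivariant for $\alpha\otimes\Ad\lambda$ and $\beta\otimes\Ad\lambda$. Its class is $[\varphi,u]$ under the canonical Morita equivalences.

\begin{lem}\label{lem:equiv}
Let $(\varphi,u),(\psi,v):(\W,\alpha)\to(\W_X,\beta_X)$ be cocycle embeddings.\\
(1) They are equivalent in $D$ for $H=\mathbb{C}$ if and only if $\hat\varphi$ and $\hat\psi$ are equivalent in $D$ for $H=\ell^2(\Gamma)$. If $D=Q$, this also holds when $(\psi,v)$ is a cocycle morphism into $\R$.\\
(2) If they are equivalent in $(\W_X)_{\mathfrak{c}}$, then they are asymptotically unitarily equivalent.\\
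(3) If, at each $x\in X$, the extensions of their fibres to $\R$ are approximately unitarily equivalent, then they are equivalent in $Q$.
\end{lem}
\begin{proof}
We shall use the factorization
\begin{equation}\label{eq:factor}
\varphi_g(a_1\alpha_g(a_2)^*)=\varphi(a_1)u_g\beta_g(\varphi(a_2))^*.
\end{equation}

(1) We may replace $\hat\varphi$ by $(\varphi\otimes\id,u\otimes1)$, and similarly for $\hat\psi$. If $c$ implements an equivalence for $H=\mathbb{C}$, then $c(t)\otimes k_t$ implements one for $\ell^2(\Gamma)$, where $(k_t)$ is a continuous approximate unit of the compact operators. Conversely, let $C$ implement an equivalence for $\ell^2(\Gamma)$, and let $c$ be its $(\iota,\iota)$ entry. By \eqref{eq:mvn},
$$
C(\varphi(a_1a_2)\otimes e_{g,h})=(\psi(a_1)\otimes e_{g,\iota})C(\varphi(a_2)\otimes e_{\iota,h})=\psi(a_1)c\varphi(a_2)\otimes e_{g,h}.
$$
Hence $C(\varphi(a)\otimes k)=c\varphi(a)\otimes k$, and likewise $C^*(\psi(a)\otimes k)=c^*\psi(a)\otimes k$. By \eqref{eq:factor}, $c$ implements an equivalence.

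(2) Let $c$ be a path of contractions implementing the equivalence, with polar decomposition $c=c_0|c|$. Put $d:=(|c|-1/2)_+$. By Proposition \ref{pro:reg}(2) and \cite[Theorem 5]{Ped}, there are unitaries $w_n\in C([n,n+1],\W_X)^\sim$ with $w_nd=c_0d$ on $[n,n+1]$. The unitary $z_n:=w_n(n)^*w_{n-1}(n)$ lies in $1+D_n$, where
$$
D_n:=\{y\in\W_X^\sim\mid yd(n)=d(n)y=0\}.
$$
For some self-adjoint $y\in D_n$, the scalar part of $e^{iy}z_n$ is $1$. So Proposition \ref{pro:reg}(3) joins $z_n$ to $1$ by unitaries in $1+D_n$. Multiply $w_n$ on the right by this path, traversed on an interval $[n,n+\varepsilon_n]$ on which $d$ varies by less than $1/n$. The resulting paths fit together to a continuous path of unitaries $w$ with $\|w(t)d(t)-c_0(t)d(t)\|\to0$. In the path algebra, \eqref{eq:mvn} now gives $w\varphi(a)=c\varphi(a)$. By \eqref{eq:factor}, $w$ implements the asymptotic unitary equivalence.

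(3) Choose a locally finite cover $(O_i)_{i\in\mathbb{N}}$ of $[0,\infty)\times X$ by relatively compact open sets, and unitaries $w_i\in\R$, such that
$$
\lim_{i\to\infty}\sup_{(t,x)\in O_i}\|w_i\varphi_g(a)(x)\tilde\beta_g(w_i)^*-\psi_g(a)(x)\|_2=0\qquad(a\in\W,\ g\in\Gamma).
$$
Since $X$ is finite dimensional, we may assume that the cover has bounded multiplicity. Let $(\chi_i)$ be a subordinate partition of unity. Let $e_i(t,x)\in L$ be the invariant projection given by the interval $[\sum_{j<i}\chi_j(t,x),\sum_{j\le i}\chi_j(t,x))$ in the last coordinate. Put
$$
c(t,x):=\sum_i\nu_{s(t)}(e_i(t,x))\,w_i .
$$
This map is bounded and $\|\cdot\|_2$-continuous, and the number of non-zero terms is bounded. Let $s(t)$ grow so fast that, in $\|\cdot\|_2$ and uniformly in $x$, the projections $\nu_{s(t)}(e_i(t,x))$ are asymptotically invariant and asymptotically commute with the relevant elements $\tilde\beta_g(w_j)$, $\varphi_g(a)(x)$ and $\psi_g(a)(x)$. These projections sum to $1$, so $c$ is a unitary in $Q$ implementing the equivalence.
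\end{proof}

Theorem B is the case of the following theorem in which $X$ is a point.

\begin{thm}\label{thm:emb}
Let $\alpha$ and $\beta$ be actions of $\Gamma$ on $\W$. Assume that $\alpha$ is outer and $N(\beta)$ is torsion-free.\\
(1) Let $\mathsf{x}\in\KK(\alpha,\beta_X)$, and let $(\theta,z):(\R,\tilde\alpha)\to(\R,\tilde\beta)$ be a cocycle embedding. Then there is a cocycle embedding $(\W,\alpha)\to(\W_X,\beta_X)$ with class $\mathsf{x}$ such that the extension of every fibre is approximately unitarily equivalent to $(\theta,z)$.\\
(2) Two cocycle embeddings $(\W,\alpha)\to(\W_X,\beta_X)$ are asymptotically unitarily equivalent if and only if they have the same class and, at each $x\in X$, the extensions of their fibres are approximately unitarily equivalent.
\end{thm}
\begin{proof}
Put $A:=\W\otimes\K(\ell^2(\Gamma))$, with the outer action $\alpha\otimes\Ad\lambda$. By Proposition \ref{pro:vanish}, Theorem \ref{thm:lift} applies to $A$ for every $H$. Unless stated otherwise, $H=\ell^2(\Gamma)$.

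(1) Let $\hat\theta:A\to M$ be associated with the restriction of $(\theta,z)$ to $\W$. Choose an equivariant lift $\Phi:A\to\Bc$ of $\hat\theta$ whose class is the image of $\mathsf{x}$. Each $r^*$ fixes $B\subset\Bc$ and $M\subset Q$, so $r^*\circ\Phi$ is a lift of $\hat\theta$ with the same class. By Theorem \ref{thm:lift} and Lemma \ref{lem:repar}, there is a unitary $w\in1+\Bc$ such that $(\psi,v):=\Ad(w)\circ(\Phi,1)$ is a cocycle morphism into $B$. Lemma \ref{lem:inj} gives $[\psi,v]=\mathsf{x}$.

For $a\in A_+$ and $x\in X$, the unitary conjugates $w(t,x)^*\psi(a)(x)w(t,x)$ converge in measure to $\hat\theta(a)$. Hence $\psi(a)(x)$ and $\hat\theta(a)$ have the same spectral distribution on $(0,\infty)$. In particular, $d_\tau(\psi(a)(x))=d_\tau(a)$.

The canonical Morita equivalences turn $\overline{\psi(A)B}$ into an equivariant correspondence from $(\W,\alpha)$ to $(\W_X,\beta_X)$, on which $\W$ acts nondegenerately by compact operators. Its underlying Hilbert module is
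$$
\overline{\psi(\W\otimes e_{\iota,\iota})(\W_X\otimes\ell^2(\Gamma))}.
$$
The fibres of this module have dimension one, so it is isomorphic to $\W_X$ by Proposition \ref{pro:reg}(2). Thus the correspondence comes from a cocycle embedding $(\varphi,u)$ with class $\mathsf{x}$.

The correspondences of $\hat\varphi$ and $(\psi,v)$ are isomorphic, and $(\psi,v)$ is conjugate to $\hat\theta$ by $q(w)$. By Lemma \ref{lem:equiv}(1), $(\varphi,u)$ and $(\theta|_{\W},z)$ are equivalent in $Q$, say by $c$. Nondegeneracy and \eqref{eq:mvn} give $\|1-c(t,x)^*c(t,x)\|_2\to0$. Hence $c(t,x)$ is asymptotically $\|\cdot\|_2$-close to unitaries of $\R$, which proves the last assertion.

(2) An asymptotic unitary equivalence gives a homotopy from a unitary conjugate of one embedding to the other. This proves the only if part.

Conversely, let $(\varphi,u)$ and $(\psi,v)$ satisfy the two conditions. By Lemma \ref{lem:equiv}(3) and (1), $\hat\varphi$ and $\hat\psi$ are equivalent in $Q$, say by $c$. As both maps are equivariant, \eqref{eq:mvn} gives
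$$
\beta_g(c)\hat\varphi(a)=\hat\psi(a)\beta_g(c)=c\hat\varphi(a)\qquad(g\in\Gamma).
$$
Lift $c$ to a contraction $\tilde c\in\Bc$, and apply the diagonal argument to $\sum_g\eta_s(g)^2\beta_g(\tilde c)$. We obtain an invariant contraction $c'\in\Bc$ such that $q(c')$ still implements the equivalence. Then
$$
w:=\exp\left(\frac{\pi}{2}\begin{pmatrix}0&-c'^*\\ c'&0\end{pmatrix}\right)
$$
is an invariant unitary. By \eqref{eq:mvn}, $\Ad(w)\circ(\hat\varphi\oplus0)$ and $0\oplus\hat\psi$ agree modulo $M_2(J)$. They also have the same class. Theorem \ref{thm:lift} for $H=\ell^2(\Gamma)\oplus\ell^2(\Gamma)$ therefore gives an invariant unitary in $1+M_2(\Bc)$ conjugating $\hat\varphi\oplus0$ to $0\oplus\hat\psi$. Its $(2,1)$ entry implements an equivalence of $\hat\varphi$ and $\hat\psi$ in $\Bc$. Lemma \ref{lem:equiv}(1) and (2) finish the proof.
\end{proof}

Fibrewise composition corresponds to the $C(X)$-linear Kasparov product on $\KK(\alpha,\beta_X)=RKK^\Gamma(X;\alpha,\beta)$. Invertibility below refers to this product. The proof of the next corollary is the asymptotic form of Elliott's intertwining argument (cf.\ \cite{Sza3}).

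\begin{cor}\label{cor:outer}
Let $\alpha$ and $\beta$ be outer actions of $\Gamma$ on $\W$, and assume that $N(\beta)$ is torsion-free. If $\tilde\alpha$ and $\tilde\beta$ are cocycle conjugate, then every invertible $\mathsf{x}\in\KK(\alpha,\beta_X)$ is the class of a continuous family of cocycle conjugacies. In particular, $\alpha$ and $\beta$ are cocycle conjugate if and only if they are $\KK$-equivalent and $\tilde\alpha$ is cocycle conjugate to $\tilde\beta$.
\end{cor}
\begin{proof}
We have $N(\alpha)=N(\beta)$. Apply Theorem \ref{thm:emb}(1) to $\mathsf{x}$ and a cocycle conjugacy of $\R$, and also to their inverses. Put $C:=\W_X\rtimes_{\alpha_X}\Gamma$ and $D:=\W_X\rtimes_{\beta_X}\Gamma$, and let $\Phi:C\to D$ and $\Psi:D\to C$ be the resulting $C(X)$-linear $*$-homomorphisms. By Theorem \ref{thm:emb}(2), there are continuous paths of unitaries $a_t,b_t\in\W_X^\sim$ with $\Ad(a_t)\circ\Psi\circ\Phi\to\id_C$ and $\Ad(b_t)\circ\Phi\circ\Psi\to\id_D$. The unitaries $y_t:=b_t\Phi(a_t)^*\in\W_X^\sim$ satisfy
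$$
\|[y_t,\Phi(c)]\|\to0,\qquad\mathrm{dist}(y_t^*dy_t,\Phi(C))\to0\qquad(c\in C,\ d\in D).
$$
Given finite subsets of $C$ and $D$, choose first $s$ and then $s'>s$ large. All the unitaries $y_s^*y_t$ with $s\le t\le s'$ almost commute with the image of the first set. The last one, $z=y_s^*y_{s'}$, has $z^*dz$ close to $\Phi(C)$ for $d$ in the second set.

The proof of \cite[Proposition 2.3.5]{Ror1} now yields unitaries $z_n$ of this form such that $\Ad(z_1\cdots z_n)\circ\Phi$ converges to an isomorphism. Each $z_n$ is joined to $1$ by a path with the same commutation estimates, so the convergence takes place along a continuous path of unitaries. The limit is $C(X)$-linear and preserves each subspace $\W_X\lambda_g$. Hence it is given by a continuous family of cocycle conjugacies, and its class is $\mathsf{x}$.
\end{proof}

For $\Gamma=\mathbb{Z}$ the $\KK$-condition is automatic by Theorem \ref{thm:HK}, and we recover \cite[Theorem A(1)]{Na4}.

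\section{Model actions}

In this section we determine the range of the invariant. The inductive limit below is in the spirit of \cite{D1}, with $\W$ in place of matrix algebras. Let $\mu^\Gamma$ be the Bernoulli shift on $\bigotimes_\Gamma M_{2^\infty}$, and let $C:=M_{2^\infty}\otimes\bigotimes_\Gamma M_{2^\infty}$ with the strongly outer action $\id\otimes\mu^\Gamma$.

\begin{lem}\label{lem:residual}
Every separable nuclear $\Gamma$-algebra $D$ is $\KK$-equivalent to a separable nuclear $\Gamma$-algebra $D'$ which has a separating sequence of equivariant $*$-homomorphisms to $C$.
\end{lem}
\begin{proof}
The cone $D_0:=C_0((0,1],D)$ is quasidiagonal \cite{V}. So there are completely positive contractions $\rho_k:D_0\to M_{2^\infty}$ which are asymptotically multiplicative and asymptotically isometric. Define equivariant endomorphisms of $D_0$ by $\sigma_t(d)(s):=d(ts)$ for $0\le t\le1$, so that $\sigma_0=0$. Let $\ell$ be a proper length function on $\Gamma$, and put $f_n(g):=\max\{0,1-\ell(g)/n\}$.

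Choose mutually orthogonal non-zero projections $e_g\in M_{2^\infty}$ for $\ell(g)\le2n$. Let $p_n\in\bigotimes_\Gamma M_{2^\infty}$ be their tensor product, with $e_g$ placed at the coordinate $g^{-1}$. Then the projections $\mu^\Gamma_g(p_n)$ with $\ell(g)\le2n$ are mutually orthogonal. Put
$$
\Lambda_n(d):=\sum_{g\in\Gamma}\rho_{k_n}\big(\sigma_{f_n(g)}(g^{-1}\cdot d)\big)\otimes\mu_g^\Gamma(p_n)\in C .
$$
If $k_n$ grows fast enough, these contractions are asymptotically multiplicative and asymptotically isometric. For $\ell(h)\le n$, we have
$$
\|h\cdot\Lambda_n(d)-\Lambda_n(h\cdot d)\|\le\sup_{|t-t'|\le\ell(h)/n}\|\sigma_t(d)-\sigma_{t'}(d)\|\to0 .
$$
Thus $D_0$ embeds equivariantly in $\ell^\infty(C)/c_0(C)$. Put $C':=C_0((0,1],C)$. Tensoring with $C_0((0,1])$ and restricting, we embed $C_0((0,1)^2,D)$ equivariantly in $\ell^\infty(C')/c_0(C')$.

Let $D'\subset\ell^\infty(C')$ be the preimage. It is separable and nuclear, and countably many point evaluations separate it. The ideal $c_0(C')$ is equivariantly contractible, and the extension is equivariantly semisplit for each finite subgroup. By Theorem \ref{thm:HK}(1) and Bott periodicity, $D'$ is $\KK$-equivalent to $D$.
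\end{proof}

\begin{pro}\label{pro:range}
Let $D$ be a separable nuclear $\Gamma$-algebra whose underlying C$^*$-algebra is $KK$-equivalent to $\{0\}$. Then $D$ is $\KK$-equivalent to a strongly outer action on $\W$.
\end{pro}
\begin{proof}
Let $\mathcal{Z}_0$ be the simple nuclear monotracial stably projectionless algebra of \cite{GL}, which is $KK$-equivalent to $\mathbb{C}$. By Robert's classification \cite{Rob1}, there are nondegenerate embeddings $\W\subset\mathcal{Z}_0\to\W$ (see \cite{GL}). We give both algebras the trivial action. With $D'$ as in Lemma \ref{lem:residual}, put
$$
P:=D'\otimes\mathcal{Z}_0+1\otimes\W\subset(D')^\sim\otimes\mathcal{Z}_0 .
$$
This is a split extension of $\W$ by $D'\otimes\mathcal{Z}_0$, so it is nuclear and $\KK$-equivalent to $D$. The map $j:\W\to P$, $j(a)=1\otimes a$, is equivariant and nondegenerate.

Since $C\rtimes\Gamma$ is simple, nuclear and monotracial, $(C\rtimes\Gamma)\otimes\W\cong\W$. Unitize the maps of Lemma \ref{lem:residual}, together with the zero map. We obtain a separating sequence of nondegenerate $*$-homomorphisms
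$$
\pi_n:P\to C\otimes\mathcal{Z}_0\to(C\rtimes\Gamma)\otimes\W\cong\W
$$
and a unitary representation $v:\Gamma\to M(\W)$ with $\pi_n(g\cdot y)=v_g\pi_n(y)v_g^*$. We arrange that each map occurs infinitely often. Put $P_n:=M_{2^n}(P)$, and define
$$
\varphi_n:P_n\to P_{n+1},\qquad\varphi_n(y):=\mathrm{diag}\big(y,\ j\circ\pi_n(y)\big),
$$
where $j\circ\pi_n$ acts entrywise. Let $P_\infty$ be the inductive limit.

The image of any non-zero element of $P_n$ eventually has a non-zero entry in $j(\W)$, and is then full. Hence $P_\infty$ is simple. Since $j$ is nondegenerate and $\W$ is monotracial, every densely finite lower semicontinuous trace on $P_n$ is bounded, and all tracial states agree on $M_{2^n}(j(\W))$. Composition with $\varphi_n$ therefore preserves tracial states and halves their norm distances. The tracial state spaces are non-empty, bounded and complete in norm, so their inverse limit is a point. Thus $P_\infty$ is monotracial.

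With the cocycle $\mathrm{diag}(1,1\otimes j(v_g))$, the map $\varphi_n$ is a cocycle embedding. It is a $\KK$-equivalence, because its second summand factors through a matrix algebra over $\W$ with the trivial action. Perturbing the actions on $P_1,P_2,\dots$ successively by cocycles, we make all $\varphi_n$ equivariant and obtain an action on $P_\infty$. For a finite subgroup $F$, nuclearity implies that the inductive limit is the homotopy limit in $KK^F$ \cite[Section 2.4]{MN}. Hence $P\to P_\infty$ is a $KK^F$-equivalence. By Theorem \ref{thm:HK}(1), it is a $\KK$-equivalence.

Finally, the Bernoulli shift on $\bigotimes_\Gamma\mathcal{Z}$ is strongly outer and $\KK$-equivalent to $\mathbb{C}$ (\cite{KN}; see also \cite[Section 1]{Ga}). So the diagonal action on $P_\infty\otimes\bigotimes_\Gamma\mathcal{Z}$ is strongly outer and $\KK$-equivalent to $D$. This algebra is simple, separable, nuclear, monotracial, $\mathcal{Z}$-stable and $KK$-equivalent to $\{0\}$, so it is isomorphic to $\W$.
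\end{proof}

\section{Main theorem}

It remains to see that the second invariant in Theorem B is trivial for strongly outer actions. This is a standard consequence of Ocneanu's theory, and we include a proof.

\begin{lem}\label{lem:vN}
If $\beta$ is strongly outer, then for any action $\alpha$ on $\W$ there is exactly one approximate unitary equivalence class of cocycle embeddings $(\R,\tilde\alpha)\to(\R,\tilde\beta)$.
\end{lem}
\begin{proof}
An embedding exists because $\tilde\alpha\otimes\tilde\beta$ is outer, hence cocycle conjugate to $\tilde\beta$.

Let $(\theta,u)$ and $(\theta',u')$ be two embeddings. By hyperfiniteness, there is a unitary $z$ in the tracial ultrapower $\R^\omega$ with $\Ad(z)\circ\theta=\theta'$. The unitaries $z_g:=u'_g\tilde\beta_g(z)u_g^*$ have the same property, and $u_h'\tilde\beta_h(z_g)u_h^*=z_{hg}$. Lemma \ref{lem:central} gives an equivariant trace-preserving embedding $\nu:L\to\R^\omega$ commuting with $\R$ and all $z_g$.

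The action underlying $L$ is essentially free, and its orbit relation is hyperfinite \cite{OW}. Take a large finite subrelation and a base point in each of its classes. Let $e_g\in L$ be the indicator of the set of points which are the $g$-translate of their base point. Then $\sum_ge_g=1$, and $\sum_g\|h\cdot e_g-e_{hg}\|_1$ is as small as we like for $h$ in a given finite set. The unitary $w:=\sum_g\nu(e_g)z_g$ satisfies $\Ad(w)\circ\theta=\theta'$ and
$$
\|u_h'\tilde\beta_h(w)u_h^*-w\|_1\le\sum_g\|h\cdot e_g-e_{hg}\|_1 .
$$
This proves the uniqueness.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Gamma$ be a countable discrete amenable group, and let $\alpha$ and $\beta$ be strongly outer actions of $\Gamma$ on $\W$.\\
(1) Every invertible element of $\KK(\alpha,\beta)$ is the class of a cocycle conjugacy.\\
(2) A separable nuclear $\Gamma$-algebra is $\KK$-equivalent to a strongly outer action on $\W$ if and only if its underlying C$^*$-algebra is $KK$-equivalent to $\{0\}$.\\
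(3) The map $(\varphi,u)\mapsto[\varphi,u]$ is a bijection from $\Emb(\alpha,\beta)$, modulo asymptotic unitary equivalence, onto $\KK(\alpha,\beta)$.\\
(4) $\pi_0(\Aut(\alpha))\cong\KK(\alpha,\alpha)^\times$ and $\pi_n(\Aut(\alpha))\cong\KK_n(\alpha,\alpha)$ for $n\ge1$.
\end{thm}
\begin{proof}
Part (1) follows from Corollary \ref{cor:outer} and Ocneanu's theorem. In (2), the only if part is clear, and the if part is Proposition \ref{pro:range}. Part (3) follows from Theorem \ref{thm:emb} and Lemma \ref{lem:vN}.

For (4), consider the homomorphism $[X,\Aut(\alpha)]\to\KK(\alpha,\alpha_X)^\times$ on free homotopy classes. It is surjective by Corollary \ref{cor:outer}. Two families with the same class are asymptotically unitarily equivalent by Theorem \ref{thm:emb} and Lemma \ref{lem:vN}. Since the unitary group of $\W_X^\sim$ is connected, they are homotopic in $\Aut(\alpha)$. Hence the homomorphism is bijective. Taking $X$ to be a point gives $\pi_0$.

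For $X=S^n$, the group $\pi_n(\Aut(\alpha))$ is the kernel of evaluation $[S^n,\Aut(\alpha)]\to\pi_0(\Aut(\alpha))$ at a base point. The kernel of evaluation in the ring $\KK(\alpha,\alpha_{S^n})$ is $\KK_n(\alpha,\alpha)$. This ideal has square zero, because any two of its elements can be supported on disjoint open discs. Therefore $\pi_n(\Aut(\alpha))\cong1+\KK_n(\alpha,\alpha)\cong\KK_n(\alpha,\alpha)$.
\end{proof}

\begin{cor}\label{cor:main}
Let $\Gamma$ be a countable discrete amenable group.\\
(1) The map $\alpha\mapsto\alpha\otimes\id_{\mathcal{O}_\infty}$ is a bijection from the cocycle conjugacy classes of strongly outer actions on $\W$ onto those of outer actions on $\mathcal{O}_2\otimes\K$.\\
(2) If $\Gamma$ is torsion-free, then every strongly outer action on $\W$ is cocycle conjugate to $\mu^\Gamma\otimes\id_{\W}$, and the space of such cocycle conjugacies is weakly contractible.\\
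(3) If $\Gamma$ has torsion, then there are continuum many cocycle conjugacy classes of strongly outer actions on $\W$.
\end{cor}
\begin{proof}
(1) We have $\W\otimes\mathcal{O}_\infty\cong\mathcal{O}_2\otimes\K$, and $\alpha\otimes\id_{\mathcal{O}_\infty}$ is outer and $\KK$-equivalent to $\alpha$. By \cite{GS2}, outer actions of $\Gamma$ on stable Kirchberg algebras are cocycle conjugate exactly when they are $\KK$-equivalent. Now apply Theorem \ref{thm:main}(1) and (2).

(2) By Theorem \ref{thm:HK}(1), every action of $\Gamma$ on $\W$ is $\KK$-equivalent to $\{0\}$. Apply Theorem \ref{thm:main}(1) and (4).

(3) Let $F\subset\Gamma$ be a subgroup of prime order $p$, acting on $M_{p^\infty}=\bigotimes_{\mathbb{N}}\mathbb{B}(\ell^2(F))$ by $\bigotimes\Ad\lambda$. For a set $\Sigma$ of primes containing $p$, let $M_\Sigma$ be the UHF algebra of infinite type with $K_0$-group $\mathbb{Z}[1/\Sigma]$, with the trivial action. Let $D_\Sigma$ be the mapping cone of the unital inclusion $M_\Sigma\to M_\Sigma\otimes M_{p^\infty}$.

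Non-equivariantly this inclusion is a $KK$-equivalence, so $\mathrm{Ind}_F^\Gamma D_\Sigma$ is $KK$-equivalent to $\{0\}$. On $K_0^F$, the inclusion induces the dimension map $R(F)\otimes\mathbb{Z}[1/\Sigma]\to\mathbb{Z}[1/\Sigma]$, and both $K_1^F$-groups vanish. By Theorem \ref{thm:main}(2), there is a strongly outer action $\alpha_\Sigma$ on $\W$ which is $\KK$-equivalent to $\mathrm{Ind}_F^\Gamma D_\Sigma$. Then
$$
K_0(\W\rtimes_{\alpha_\Sigma}\Gamma)\cong K_0^F(D_\Sigma)\cong\mathbb{Z}[1/\Sigma]^{p-1},
$$
and this group determines $\Sigma$.
\end{proof}

\end{document}
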